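\documentclass[11pt,letterpaper]{amsart}

\usepackage{amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem*{ThmG}{Theorem G}

\newcommand{\Z}{\ensuremath{\mathbb{Z}}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\mail}{\operatorname{mail}}
\newcommand{\name}{\operatorname{name}}

\begin{document}

\title[]{Potts Meets M\"obius: Subexponential Subset Convolution on Sparse Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Tutte polynomial of every graph with $m$ edges can be
computed deterministically in time
\[
  2^{O(m(\log\log m)^2/\sqrt{\log m})}=2^{o(m)}\,.
\]
In particular, the chromatic polynomial, the reliability polynomial, and the
number of acyclic orientations of an $n$-vertex graph of bounded average degree
take $2^{o(n)}$ time, where fast subset convolution takes $2^nn^{O(1)}$.
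The same bound holds, over any commutative ring, for the Potts model with
polynomially many colors and arbitrary external fields, and more generally for
every spin model with polynomially many colors whose edge matrices are sums of
a constant number of rank-one matrices and weighted permutation matrices.

We build on the recent subexponential algorithms for constraint satisfaction.
Applied directly, these pay for all $\log m$ bits of a color on every edge and
are slower than exhaustive search. We reduce the payment to
$O((\log\log m)^2)$ bits per edge on average, while counting each configuration
exactly once. Further consequences are subexponential algorithms on sparse
graphs for Steiner forest, multicut, disjoint paths, and the iterated subset
convolution of an arbitrary function supported on small connected sets.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and Main Result}

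The subset convolution of two functions on the subsets of an $n$-element set
$V$ is $(f*g)(S)=\sum_{T\subseteq S}f(T)g(S\setminus T)$. Bj\"orklund,
Husfeldt, Kaski, and Koivisto \cite{BHKK07} computed it in $O(n^22^n)$ ring
operations. Most applications need only one value of an iterated convolution,
\begin{equation}
\label{eq:iterated}
  (f_1*\cdots*f_q)(V)=\sum_{S_1\sqcup\cdots\sqcup S_q=V}f_1(S_1)\cdots f_q(S_q)\,,
\end{equation}
where the functions $f_a$ have short descriptions. Neither the input nor the
output then forces exponential time.

A central example is the \emph{Potts model} on a graph $G=(V,E)$, in which
\begin{equation}
\label{eq:potts-f}
  f_a(S)=\prod_{v\in S}h_v(a)\prod_{e\in E,\ e\subseteq S}\bigl(1+w_e(a)\bigr)\,.
\end{equation}
Evaluating (\ref{eq:iterated}) for $q=1,2,\ldots,n+1$ gives the Tutte
polynomial of $G$ in $2^nn^{O(1)}$ time \cite{BHKK08}. Exponential time was
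long believed to be necessary even for sparse graphs, because the counting
exponential time hypothesis (\#ETH) excludes time $2^{o(m)}$, where $m=|E|$
\cite{BDR19,Cur18,DHMTW14}.

That hypothesis has now been refuted \cite{Ant26,Gas26,Ope26}. The new
algorithms save a factor of order $\sqrt{\log m}$ in the exponent, and so they
evaluate the Potts model in $2^{O(m\log q/\sqrt{\log m})}$ operations. This is
subexponential when $\log q=o(\sqrt{\log m})$. For $q$ near $n$, however, the
bound is $2^{O(m\sqrt{\log m})}$, which is worse than listing all subsets of
the edges. Our main result replaces the factor $\log q$ by $(\log\log m)^2$.

We prove it for a wider class of models. Let $R$ be a commutative ring, and let
$[q]=\{1,2,\ldots,q\}$ be the set of \emph{colors}. A $q\times q$ matrix $M$
over $R$ is \emph{free} if $M(a,b)=\alpha(a)\beta(b)$, and \emph{binding} if
$M(a,b)=\alpha(a)\,[b=\pi(a)]$ for a permutation $\pi$ of $[q]$. Here
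$\alpha,\beta\colon[q]\to R$, and a bracketed statement equals $1$ if it is
true and $0$ otherwise. A \emph{$\kappa$-term model} on a loopless multigraph
$G$ has a function $h_v\colon[q]\to R$ for each vertex $v$, and a matrix $M_e$
for each edge $e=uv$, whose endpoints are taken in a fixed order. Each $M_e$ is
given as a sum of $\kappa$ free or binding matrices. The \emph{partition
function} of the model is
\begin{equation}
\label{eq:Z}
  Z=\sum_{\sigma\colon V\to[q]}\ \prod_{v\in V}h_v(\sigma_v)
    \prod_{e=uv\in E}M_e(\sigma_u,\sigma_v)\,.
\end{equation}
The Potts model is the $2$-term model with $M_e(a,b)=1+w_e(a)[a=b]$.
Throughout, logarithms are binary and
\[
  \varphi(m)=\frac{m(\log\log m)^2}{\sqrt{\log m}}\,.
\]

\begin{Thm}
\label{thm:main}
Let $c$ be a constant. The partition function of a $\kappa$-term model with $q$
colors, $m$ edges, and no isolated vertices can be computed over any
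commutative ring in $2^{O(\varphi(m)\log(2\kappa))}$ operations, provided that
$q,\kappa\leq m^c$.
\end{Thm}

The main tool in the proof also handles functions with no product structure,
as long as they are supported on connected sets. Write $f^{*k}$ for the
convolution of $k$ copies of $f$.

\begin{Thm}
\label{thm:connected}
Let $G$ be a graph with $n$ vertices and maximum degree $\Delta\geq2$. Let $f$
be a function from vertex sets to a commutative ring, given by an oracle, that
is nonzero only on nonempty connected sets of at most $n^{1/20}$ vertices. Then
$f^{*k}(V)$ can be computed for all $k\leq n$ in
$2^{O(n\log\Delta\log\log n/\sqrt{\log n})}$ operations.
\end{Thm}

\subsection{Application to Specific Computational Problems}

Over the integers, Theorem~\ref{thm:main} has the following consequence. All
our algorithms are deterministic. Input graphs are assumed to have no isolated
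vertices, so that $n\leq2m$.

\begin{Thm}
\label{thm:tutte}
All coefficients of the Tutte polynomial of a multigraph with $m$ edges can be
computed in $2^{O(\varphi(m))}$ time.
\end{Thm}

This covers the chromatic, flow, and reliability polynomials, and the numbers
of forests, connected spanning subgraphs, and acyclic orientations. The time is
$2^{o(n)}$ whenever the average degree is at most $(\log n)^{1/2-\epsilon}$ for
a constant $\epsilon>0$. No assumption about separators is made, so the graph
may be an expander.

The freedom to choose weights in Theorem~\ref{thm:main} gives more. Taking
$M_e(a,b)=1-[a=b]$ and letting $h_v$ be the indicator of a list, we count list
colorings with polynomially many colors. In \S\ref{sect:tutte} we compute the
exact reliability of a network with any set of terminals and individual edge
probabilities. We also solve connectivity problems in which the number of
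terminals is unrestricted.

\begin{Thm}
\label{thm:opt}
Given an undirected graph with $m$ edges, edge weights in\/
$\{1,2,\ldots,U\}$, and $k$ pairs of vertices, one can compute
\begin{enumerate}
\item[(a)] the minimum weight of a Steiner forest in
  $2^{O(\varphi(m))}U^{O(1)}$ time;
\item[(b)] the minimum weight of a multicut in
  $2^{O(\varphi(m+k))}U^{O(1)}$ time;
\item[(c)] whether the pairs can be joined by vertex-disjoint paths in
  $2^{O(\varphi(m))}$ time.
\end{enumerate}
\end{Thm}

\subsection{Related Research and Discussion}

For general graphs, the Tutte polynomial can be computed in $2^nn^{O(1)}$ time,
and the base improves to $2-\epsilon_\Delta$ for maximum degree $\Delta$
\cite{BHKK08}. Subexponential algorithms were known for graphs with small
separators, such as planar graphs \cite{SIT95}. We are not aware of an earlier
$2^{o(m)}$-time algorithm for the Tutte polynomial, the chromatic polynomial, or
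the reliability polynomial, even for cubic graphs.

The closest earlier work is that of Gaspers \cite{Gas26}, who extends the
satisfiability algorithms of Anthropic \cite{Ant26} and OpenAI \cite{Ope26} to
constraints with values in a ring. We use his main theorem, restated as
Theorem~G in \S\ref{sect:engine}. It comes from a recent preprint, and all our
running times depend on it. Gaspers also computes the chromatic \emph{number}
in $2^{O(m\log\log m/\sqrt{\log m})}$ time, which is slightly faster than
reading it from Theorem~\ref{thm:tutte}. Among other problems treated in
\cite{BHKK07}, subexponential algorithms are now known for Steiner tree, in
terms of the number of vertices \cite{HM26}, and for covering by small sets
\cite{CMZ26,KKN26}. Chen, Mao, and Zhang \cite{CMZ26} decide covering and
partitioning by arbitrary sets of size $o(\log n)$. Theorem~\ref{thm:connected}
is incomparable with their result: it requires connected sets, but it counts,
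and it allows sets of polynomial size.

Our proof uses two classical ideas. Expanding each edge matrix into its terms
is the random cluster expansion of Fortuin and Kasteleyn \cite{FK72}. Cutting a
graph into balls with small boundaries goes back to Awerbuch \cite{Awe85}; a
stopping rule that compares the volumes of nested balls appears in the work of
Seymour \cite{Sey95}. To these we add two steps. First, we give a stopping rule
under which either few edges leave a ball, or its boundary is close to a very
small core. The colors of the core can be guessed, and a color on the boundary
is then specified by a short walk to the core. Second, we show how to check
cheaply that the balls fit together, although each of them may follow an
unpredictable route through the graph.

We do not break the $2^n$ barrier in general. Whether the chromatic number or
the Tutte polynomial of a dense graph, or (\ref{eq:iterated}) for arbitrary
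functions on small sets, can be computed in $(2-\epsilon)^n$ time is left open.
What we show is that, on sparse graphs, a large number of colors does not force
exponential time in these models.

\subsection{Organization}

Section~\ref{sect:tours} develops the tool for fitting connected pieces
together and derives Theorem~\ref{thm:connected}. Section~\ref{sect:main}
proves Theorem~\ref{thm:main}. Section~\ref{sect:applications} passes from ring
operations to running time and proves Theorems~\ref{thm:tutte}
and~\ref{thm:opt}.

\section{Summing over Tours in a Graph}
\label{sect:tours}

In this section and the next, $R$ is a commutative ring with identity. An
\emph{operation} is a step of a random access machine on which arithmetic in
$R$ has unit cost. We assume that $n$ exceeds a suitable constant.

\subsection{Constraints with Values in a Ring}
\label{sect:engine}

A \emph{constraint system} has finitely many variables, each with a finite
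domain, and finitely many constraints. A constraint is a table that assigns an
element of $R$ to every assignment of a set of variables, called its
\emph{scope}. The \emph{value} of the system is the sum, over all assignments
of all variables, of the product of the constraints. The \emph{width} of a
constraint is the sum of the logarithms of the domain sizes in its scope.

\begin{ThmG}[Gaspers {\cite[Theorem 27]{Gas26}}]
If the widths of the constraints are at most $B$ and sum to $L$, then the value
of the system can be computed deterministically in
$2^{O(L/\sqrt{\log(2+L/B)})}$ operations, in addition to reading the input.
\end{ThmG}

We will use few constraints, each with a large table. It helps to regard a
constraint as a processor and a shared variable as a communication channel.
Only the total amount of communication enters $L$.

\subsection{Tours and Schedules}

Let $G$ be a simple graph on $V=[n]$ with maximum degree at most $\Delta$, and
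put $d=\lceil\log(\Delta+4)\rceil$. A \emph{tour} is a sequence
\[
  \tau=\bigl((v_1,z_1),\ldots,(v_t,z_t)\bigr)
\]
of \emph{stops}, where each $z_i$ is a possibly empty binary string and
consecutive vertices are equal or adjacent. Its \emph{size} is
$\|\tau\|=dt+\sum_i|z_i|$. A \emph{schedule} assigns to each vertex $v$ a tour
$\tau_v$ that is either empty or begins at $v$. In a schedule, $\mail(u)$
denotes the multiset of nonempty strings in all the stops at $u$.

Suppose that every vertex $v$ has two functions with values in $R$, a function
$F_v$ of tours and a function $\Phi_v$ of multisets of strings. The
\emph{weight} of a schedule is
\begin{equation}
\label{eq:weight}
  \prod_{v\in V}F_v(\tau_v)\,\Phi_v\bigl(\mail(v)\bigr)\,.
\end{equation}
The schedule is \emph{live} if none of these $2n$ factors is zero.

\begin{Lem}
\label{lem:tours}
Let $W\geq n$ be a given integer. Suppose that in every live schedule the sizes
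of the tours sum to at most $W$, each tour has size at most $n^{1/10}$, and
there are at most $n^{1/10}$ stops at each vertex. Suppose that $F_v$ and
$\Phi_v$ can be evaluated in $2^{\sqrt n}$ operations on arguments within these
bounds. Then the sum of the weights of all schedules can be computed in
$2^{O(W\log\log n/\sqrt{\log n})}$ operations.
\end{Lem}

The next three subsections prove the lemma. We may redefine $F_v$ to be zero on
tours of size greater than $n^{1/10}$, and $\Phi_v$ to be zero on multisets in
which the number of strings or the length of a string exceeds $n^{1/10}$. This
affects no live schedule. We may also assume that $W\leq n^{2}$.

\subsection{Delivering the Mail}

Let $H$ be the union of $G$ and a balanced binary tree on $V$. Then $H$ has
maximum degree less than $2^d$ and diameter at most $2\log n$. Put
$J=\lceil\log\log n\rceil$, so that $2^J\geq\log n$.

Given a schedule, we deliver the stops in rounds $j=0,1,\ldots,J$. At the start
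of round $0$, the vertex $v$ holds $\tau_v$, unless it is empty. At the start
of a later round, $v$ holds the tours that it received in the previous round.
In round $j$, every vertex cuts each tour that it holds into consecutive
\emph{blocks} of $2^{J-j}$ stops, the last block possibly being shorter, and
sends each block to the vertex at which the block begins. After round $J$,
every vertex has received exactly the stops at that vertex.

A \emph{message} is a pair $(u,\rho)$, consisting of a sender $u$ and a
nonempty tour $\rho$. Its recipient $u'$ is the first vertex of $\rho$. Define
\[
  \cost(u,\rho)=4\bigl(d\cdot\dist_H(u,u')+\|\rho\|\bigr)\,.
\]
We claim that the messages made in one round from a tour $\rho$ have total cost
at most $12\|\rho\|$. The holder of $\rho$ is its first vertex, so the first
block travels distance zero. In round $0$, any other block travels distance at
most $2\log n\leq2\cdot2^J$. In round $j\geq1$, there is at most one other
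block, and it travels distance at most $2^{J-j}$. In both cases the preceding
block has $2^{J-j}$ stops, so $d$ times the distance is at most twice the size
of the preceding block. Summing over the blocks gives the claim.

Now consider one round for a live schedule. By the claim, all messages together
cost at most $12W$. The tours held by a vertex $u$ begin with distinct stops at
$u$, so there are at most $n^{1/10}$ of them. The same is true of the blocks
that $u$ receives. Every tour has size at most $n^{1/10}$. Hence the messages
sent by $u$ cost at most $12n^{1/5}$ in total, and so do those received by $u$.

\subsection{Counting the Messages}

The cost of a message can be much smaller than the $\log n$ bits needed to
identify its sender. We show that the cost nevertheless suffices to encode
messages in bulk.

A tour with a known first vertex can be encoded by writing, for each stop, $d$
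bits for the move and $2|z_i|+1$ bits for the string. For a tour of size $s$,
this takes at most $2s$ bits. A nonempty tour has size $s\geq2$, so there are
at most $2^{3s}$ tours of size $s$ with a given first vertex. There are at most
$2^{dk}$ vertices at distance $k$ in $H$ from a given vertex. Thus, summing over
all possible messages with a given sender, or over all those with a given
recipient, we have
\begin{equation}
\label{eq:kraft}
  \sum 2^{-\cost(u,\rho)}\leq\sum_{k\geq0}2^{-3dk}\sum_{s\geq2}2^{-s}\leq1\,.
\end{equation}

Partition $V$ arbitrarily into $K=\lceil n^{1/3}\rceil$ groups
$V_1,\ldots,V_K$ of at most $\lceil n^{2/3}\rceil$ vertices each. Let
$\mu_{ii'}$ be the sum of $2^{-\cost(u,\rho)}$ over all possible messages from
$V_i$ to $V_{i'}$. By (\ref{eq:kraft}),
\begin{equation}
\label{eq:mu}
  \sum_{i'}\mu_{ii'}\leq|V_i|\qquad\text{and}\qquad
  \sum_{i}\mu_{ii'}\leq|V_{i'}|\,.
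\end{equation}
We have $(1-x)^{-1}\leq4^x$ for $0\leq x\leq1/2$. Therefore the number of
multisets of messages from $V_i$ to $V_{i'}$ with total cost $T$ is at most
\begin{equation}
\label{eq:domain}
  2^{T}\prod_{(u,\rho)}\bigl(1-2^{-\cost(u,\rho)}\bigr)^{-1}
  \leq2^{T+2\mu_{ii'}}\,,
\end{equation}
where the product is over all possible messages from $V_i$ to $V_{i'}$.

The \emph{traffic} of a schedule is the array $(T_{jii'})$, where $T_{jii'}$ is
the total cost of the messages sent from $V_i$ to $V_{i'}$ in round $j$. Call
an array of nonnegative integers \emph{admissible} if, for each $j$, the
$K\times K$ matrix $(T_{jii'})$ has total sum at most $12W$, and row and column
sums at most $12n^{1/5}\lceil n^{2/3}\rceil$. We have seen that every live
schedule has admissible traffic. The number of admissible arrays is at most
$(12W+1)^{(J+1)K^2}=2^{O(n^{3/4})}$. It thus suffices to sum the weights of the
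schedules with one given admissible traffic.

\subsection{The Constraint System}

Fix an admissible array. Introduce a variable $X_{jii'}$ whose domain consists
of the multisets of messages from $V_i$ to $V_{i'}$ with total cost $T_{jii'}$.
If a domain is empty, then the desired sum is zero.

There is one constraint for each group $V_i$. Its scope consists of all the
variables that describe messages from or to $V_i$. The constraint is zero
unless, for each $u\in V_i$ and each $j\geq1$, the messages from $u$ in round
$j$ are exactly those obtained by cutting the tours sent to $u$ in round $j-1$.
If this test succeeds, then the constraint has the value
\[
  \Biggl(\sum_{(\tau_v)_{v\in V_i}}\ \prod_{v\in V_i}F_v(\tau_v)\Biggr)
  \prod_{u\in V_i}\Phi_u(Y_u)\,.
\]
Here the sum is over the families of tours that produce the given messages from
$V_i$ in round $0$, and $Y_u$ is the multiset of nonempty strings sent to $u$
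in round $J$.

Expand the product of all the constraints. Choosing a summand for each group
means choosing a schedule. The schedule determines the variables of round $0$,
and the tests then determine those of every later round. Thus each schedule
with the given traffic contributes its weight (\ref{eq:weight}) exactly once,
and no other terms occur.

By (\ref{eq:mu}), (\ref{eq:domain}), and admissibility, the largest width and
the sum of the widths satisfy
\[
  B=O\bigl(Jn^{13/15}\bigr)=O\bigl(n^{9/10}\bigr)\,,\qquad
  L\leq2(J+1)(12W+2n)=O(W\log\log n)\,.
\]
An assignment to a scope can be written in $O(n^{9/10}\log n)$ bits. So can a
family of tours that produces its messages in round $0$, because the total size
of the tours is at most the total cost of these messages. Hence exhaustive
search lists all the domains and tables in $2^{O(n^{9/10}\log n)}$ operations.

Now apply Theorem~G. If $L\leq n^{19/20}$, then it takes $2^{O(n^{19/20})}$
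operations. Otherwise $\log(2+L/B)=\Omega(\log n)$, and it takes
$2^{O(W\log\log n/\sqrt{\log n})}$ operations. Since $W\geq n$, this last bound
absorbs all the others, including the number of admissible arrays.
Lemma~\ref{lem:tours} is proved.

\subsection{Convolution over Connected Sets}

Theorem~\ref{thm:connected} follows quickly. For each nonempty connected set
$S$, let $\tau(S)$ be the tour that traverses $S$ depth first from $\min S$,
trying neighbors in increasing order. It carries the one-bit string $\mathtt0$
at the first visit to each vertex and the empty string elsewhere. It has fewer
than $2|S|$ stops and size at most $(2d+1)|S|$, and it determines $S$.

Work over $R[y]/(y^{n+1})$. Let $F_v$ be $1$ on the empty tour, $yf(S)$ on
$\tau(S)$ when $\min S=v$, and zero otherwise. Let $\Phi_u$ be $1$ on the
multiset consisting of one copy of $\mathtt0$, and zero otherwise. A live
schedule then describes a partition of $V$ into connected sets of at most
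$n^{1/20}$ vertices. So Lemma~\ref{lem:tours} applies with $W=(2d+1)n$. In the
sum of the weights, the coefficient of $y^k$ is the sum of $\prod_Sf(S)$ over
the unordered partitions of $V$ into $k$ parts. Multiplying it by $k!$ gives
$f^{*k}(V)$, which proves Theorem~\ref{thm:connected}.

\section{Many Colors over a Ring}
\label{sect:main}

\subsection{Edge States}

We first reduce the degrees. Replace each vertex $v$ of degree $\delta$ by a
path of $\delta$ copies, and attach one original edge to each copy. The path
edges carry the identity matrix, which is binding, padded with zero matrices to
$\kappa$ terms. One copy carries $h_v$ and the others carry the constant $1$.
This preserves $Z$. From now on, $G$ is a simple graph on $V=[n]$, with $n=2m$
and maximum degree at most $3$. We number the edges at each vertex by two-bit
\emph{ports}.

A \emph{state} of an edge $e$ is a choice of one of the $\kappa$ terms of
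$M_e$. The edge is \emph{active} if the chosen term is binding. A
\emph{configuration} consists of a state for each edge and a color $\sigma_v$
for each vertex, such that the colors are \emph{consistent}: on every active
edge $e=uv$ we have $\sigma_v=\pi(\sigma_u)$, where $\pi$ is the permutation of
the chosen term. Note that across an active edge, either color determines the
other. Expanding (\ref{eq:Z}) gives
\begin{equation}
\label{eq:expanded}
  Z=\sum_{\text{configurations}}\ \prod_{u\in V}g_u\,,
\end{equation}
where $g_u$ is the product of $h_u(\sigma_u)$ and the factors
$\alpha(\sigma_u)$ and $\beta(\sigma_u)$ that the chosen terms contribute at
the endpoint $u$. Thus $g_u$ depends only on $\sigma_u$ and the states of the
edges at $u$.

Our plan is to cut the graph of active edges into small connected pieces and to
describe each piece by a tour. Two pieces joined by an active edge must agree
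on a color. Put
\[
  \Lambda=\lceil\log(nq)\rceil\qquad\text{and}\qquad
  \ell=\lceil\log\Lambda\rceil=O(\log\log n)\,.
\]
Writing out the color takes up to $\Lambda$ bits per edge. We will manage with
$O(\ell\log(2\kappa))$ bits per vertex on average.

\subsection{Growing a Ball}
\label{sect:ball}

Let $A$ be a graph of maximum degree at most $3$, and let $v$ be a vertex of
$A$. Let $B_r$ be the set of vertices within distance $r$ of $v$, let
$b_r=|B_r|$, and let $o_r$ be the number of edges with exactly one endpoint in
$B_r$. For an integer $r\geq0$ and $h\in\{1,2,4,\ldots,2^\ell\}$, call the pair
$(r,h)$ \emph{good} if
\begin{enumerate}
\item[(i)] $h\,o_r\leq24\ell\,b_r$, and
\item[(ii)] $h=2^\ell$ or $b_{\max(0,r-h)}\leq4^{-\ell}b_r$.
\end{enumerate}

\begin{Lem}
\label{lem:ball}
There is a good pair $(r,h)$ with $b_r\leq4^{(\ell+1)^2}$.
\end{Lem}

Suppose that there is none. We show that the ball must then grow faster and
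faster. Let $h_j=2^{\ell-j}$ and $r_0=0$. Let $r_{j+1}$ be the least $r$ with
$b_r\geq4^\ell b_{r_j}$, or $\infty$ if there is no such $r$. We claim that for
$j=0,1,\ldots,\ell$ the radius $r_j$ is finite and
\begin{equation}
\label{eq:induction}
  b_{r_j}\leq4^{(\ell+1)j}\,,\qquad
  r_j-r_{j-1}\leq h_j/2\quad\text{if $j\geq1$}\,.
\end{equation}
This is clear for $j=0$. Assume it for some $j\leq\ell$, and consider any $r$
with $r_j\leq r<r_{j+1}$ and $r\leq r_j+h_j/2$. Then
$b_r<4^\ell b_{r_j}\leq4^{(\ell+1)^2}$, so $(r,h_j)$ is not good. But it
satisfies (ii). Indeed, either $j=0$, or $r-h_j\leq r_{j-1}$ and
$b_r\geq b_{r_j}\geq4^\ell b_{r_{j-1}}$. Hence (i) fails, that is,
\begin{equation}
\label{eq:fast}
  o_r>24\ell\,b_r/h_j\,.
\end{equation}
Taking $r=r_j$ and using $o_r\leq3b_r$, we obtain
\begin{equation}
\label{eq:hbig}
  h_j>8\ell\,.
\end{equation}
In particular, $h_j/4$ is an integer. Since $1+x\geq2^x$ for $0\leq x\leq1$,
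it follows from (\ref{eq:fast}) that
\[
  b_{r+1}\geq b_r+o_r/3>(1+8\ell/h_j)\,b_r\geq2^{8\ell/h_j}b_r\,.
\]
If $r_{j+1}>r_j+h_j/4$, then $h_j/4$ applications of this inequality give
$b_{r_j+h_j/4}\geq4^\ell b_{r_j}$, contrary to the definition of $r_{j+1}$.
Thus $r_{j+1}-r_j\leq h_j/4=h_{j+1}/2$. Moreover,
$b_{r_{j+1}}\leq4b_{r_{j+1}-1}<4^{\ell+1}b_{r_j}$. This completes the induction
for (\ref{eq:induction}). But then (\ref{eq:hbig}) holds for $j=\ell$, although
$h_\ell=1$. This contradiction proves Lemma~\ref{lem:ball}.

To \emph{carve} $A$ from $v$ means to take the lexicographically least good
pair $(r,h)$ and to form the \emph{piece} $P=B_r$. Its \emph{core} is
$C=\emptyset$ if $h=2^\ell$, and $C=B_{\max(0,r-h)}$ otherwise. We record four
properties.
\begin{enumerate}
\item[(P1)] $|P|\leq4^{(\ell+1)^2}=n^{o(1)}$ and $|C|\leq4^{-\ell}|P|$.
\item[(P2)] At most $24\ell|P|/h$ edges of $A$ leave $P$.
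\item[(P3)] If $h<2^\ell$, then every vertex of $P$ is joined to $C$ by a path
  in $A$ of length at most $h$.
\item[(P4)] If another graph of maximum degree at most $3$ has the same edges
  incident with $P$ as $A$ does, then carving it from $v$ gives the same piece,
  core, and pair $(r,h)$.
\end{enumerate}
The first three follow from the definitions and Lemma~\ref{lem:ball}. For the
last, the edges incident with $P$ determine $B_i$ and $o_i$ for all $i\leq r$,
and so they determine which pairs with radius at most $r$ are good.

\subsection{The Canonical Partition and Its Directory}

Given a configuration, partition $V$ as follows. Let $v$ be the least vertex
not yet assigned to a piece. Carve from $v$ the graph of active edges induced
on the unassigned vertices, and repeat. We call the result the \emph{canonical
partition}, and we call $v=\min P$ the \emph{leader} of its piece $P$. The
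leaders increase from one piece to the next.

The \emph{directory} of the configuration is the partial function $\Gamma$ from
$V$ to $[q]\times V$ that is defined on the union of the cores by
\[
  \Gamma(u)=(\sigma_u,\ \text{the leader of the piece containing $u$})\,.
\]
By (P1), it has at most $4^{-\ell}n\leq n/\Lambda^2$ entries. The number of
partial functions with so few entries is at most
\begin{equation}
\label{eq:directories}
  (1+n^2q)^{n/\Lambda^2}=2^{O(n/\log n)}\,.
\end{equation}
We try all of them. From now on, fix one such $\Gamma$. It remains to compute
the contribution $Z_\Gamma$ to (\ref{eq:expanded}) of the configurations whose
directory is $\Gamma$.

\subsection{Short Names for Colors}

A \emph{name at a vertex $x$} is a binary string of one of the following two
forms. Each name denotes exactly one pair $(a,y)\in[q]\times V$.

A \emph{literal} name is the bit $\mathtt0$ followed by a $\Lambda$-bit code of
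$(a,y)$.

An \emph{indirect} name is the bit $\mathtt1$ followed by a description of a
walk from $x$ to a vertex $u$ in the domain of $\Gamma$. Each step is described
by a port and a binding state of the edge at that port, in
$2+\lceil\log\kappa\rceil$ bits. Let $\Gamma(u)=(a',y)$. Then the name denotes
$(a,y)$, where $a$ is the unique color at $x$ that is carried to $a'$ by
consistency along the walk.

Let $\name_x(a,y)$ be the shortest name at $x$ that denotes $(a,y)$, with ties
broken lexicographically. For each $x$, the function $\name_x$ is injective.
It depends only on the model and on $\Gamma$, and it can be computed in
polynomial time by trying all strings of at most $\Lambda+1$ bits.

Suppose that $x$ belongs to a canonical piece, with leader $v$ and pair
$(r,h)$, of a configuration with directory $\Gamma$. Then
\begin{equation}
\label{eq:short}
  |\name_x(\sigma_x,v)|\leq h\bigl(3+\lceil\log\kappa\rceil\bigr)\,.
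\end{equation}
Indeed, if $h=2^\ell$, then $h\geq\Lambda$ and the literal name is short
enough. Otherwise, the path in (P3), with the states that the configuration
gives to its edges, is an indirect name that is short enough.

\subsection{Describing One Piece}

We now replace the sequential definition of the canonical partition by
conditions that the pieces can check separately. A \emph{description} with
leader $v$ consists of the following data:
\begin{enumerate}
\item[(a)] a set $P\subseteq V$ with $\min P=v$;
\item[(b)] a state for every edge incident with $P$ and a color $\sigma_u$ for
  every $u\in P$, consistent on the active edges inside $P$;
\item[(c)] for every active edge with exactly one endpoint in $P$, a
  designation as an \emph{export} or an \emph{import};
\item[(d)] for every import $e$, a vertex $y_e<v$.
\end{enumerate}
Its weight is $\prod_{u\in P}g_u$. Consider the graph formed by $P$, the active
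edges inside $P$, and the exports with their other endpoints. The description
is \emph{legal} if carving this graph from $v$ gives the piece $P$, and if the
restriction of $\Gamma$ to $P$ is exactly the function $u\mapsto(\sigma_u,v)$
on the resulting core.

A description assigns a \emph{token} to every edge $e=uu'$ with $u\in P$ and
$u'\notin P$. The token begins with the state of $e$, in
$\lceil\log\kappa\rceil$ bits. If $e$ is inactive, that is all. If $e$ is
active, then one more bit specifies an endpoint $x$ of $e$, the \emph{source},
and this is followed by $\name_x(a,y)$. For an export, we take
\[
  x=u\,,\qquad a=\sigma_u\,,\qquad y=v\,.
\]
For an import, we take $x=u'$ and $y=y_e$, and we let $a$ be the color at $u'$
that is consistent with $\sigma_u$.

A family of legal descriptions is \emph{compatible} if its sets $P$ partition
$V$ and every edge between two of the sets gets the same token from both.

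\begin{Lem}
\label{lem:bijection}
The configurations with directory $\Gamma$ are in bijection with the compatible
families. The sets of a family are the canonical pieces of its configuration,
and the product of the weights of its descriptions is $\prod_{u\in V}g_u$.
\end{Lem}

Given a configuration with directory $\Gamma$, describe each canonical piece by
the given states and colors. Designate an active edge between two pieces as an
export of the earlier piece and an import of the later piece, and let $y_e$ be
the leader of the earlier piece. These descriptions are legal by (P4), and the
tokens agree by construction. Different configurations give different families.

Conversely, take a compatible family. The two tokens of an edge between two
sets agree on its state. If the edge is active, then they agree on its source,
so it is an export of one set and an import of the other. Because $\name_x$ is
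injective, they also agree on $(a,y)$. Agreement on $a$ says that the colors
are consistent across the edge, so the family defines a configuration.
Agreement on $y$ says that $y_e$ is the leader of the exporting set. By (d),
this leader is smaller than that of the importing set.

List the sets as $P_1,P_2,\ldots$ in increasing order of their leaders. The
leader of $P_i$ is then the least vertex outside
$P_1\cup\cdots\cup P_{i-1}$. By what we just showed, the exports of $P_i$ are
exactly the active edges from $P_i$ to later sets. Legality and (P4) now imply,
by induction on $i$, that $P_i$ is the $i$th canonical piece, with the same
core. As the sets cover $V$, legality also implies that the directory is
$\Gamma$. All the data in (a)--(d) are therefore those obtained from the
configuration in the first direction. This proves Lemma~\ref{lem:bijection}.

\subsection{Fitting the Pieces Together}

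We associate a tour with each legal description. The tour traverses $P$ depth
first from the leader along active edges, trying neighbors in increasing order.
At the first visit to $u$, it carries the \emph{marker} $\mathtt0$. Then, for
each edge $e$ from $u$ to $V\setminus P$ in turn, it makes two further stops.
The first is at the smaller endpoint of $e$ and carries the bit $\mathtt1$, the
port of $e$ at that endpoint, and the token of $e$. The second is at $u$ and
carries the empty string. The tour has at most $8|P|$ stops.

Let $F_v$ be $1$ on the empty tour. On a nonempty tour $\tau$, let it be the
sum of the weights of the legal descriptions with leader $v$ and tour $\tau$.
Let $\Phi_u$ be $1$ if the mail of $u$ contains exactly one marker and all its
tokens with the same port are equal, and let it be $0$ otherwise.

If every vertex receives exactly one marker, then the described sets partition
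$V$, and every edge between two sets has both of its tokens delivered to its
smaller endpoint. Thus the functions $\Phi_u$ together test precisely for
compatibility. By Lemma~\ref{lem:bijection}, the sum of the weights of all
schedules is $Z_\Gamma$.

It remains to verify the hypotheses of Lemma~\ref{lem:tours}. A live schedule
comes from at least one compatible family, and hence from the canonical
partition of a configuration with directory $\Gamma$. Consequently, there are
$O(1)$ stops at each vertex. By (P1), each tour has size
$O(|P|(\Lambda+\log(2\kappa)))=n^{o(1)}$. Apart from the names, the tours have
total size $O(n\log(2\kappa))$. Each name belongs to an export and is carried by
two tours. By (P2) and (\ref{eq:short}), the names of the exports of a piece
$P$ have total length at most
\[
  \frac{24\ell|P|}{h}\cdot h\bigl(3+\lceil\log\kappa\rceil\bigr)
  =O\bigl(\ell\,|P|\log(2\kappa)\bigr)\,.
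\]
So we can take $W=O(n\ell\log(2\kappa))$. The function $\Phi_u$ is easy to
evaluate. To evaluate $F_v$, we list all descriptions that satisfy the size
bound in (P1). There are $2^{n^{o(1)}}$ of them, and each is processed in
polynomial time.

Lemma~\ref{lem:tours} now computes $Z_\Gamma$ in
$2^{O(\varphi(n)\log(2\kappa))}$ operations. By (\ref{eq:directories}), summing
over all $\Gamma$ stays within this bound. Since $n=2m$, we have proved
Theorem~\ref{thm:main}.

\section{Applications}
\label{sect:applications}

In each application below, $\kappa=2$, the number of colors is polynomial in
$m$, and $Z$ is a nonnegative integer. We apply Theorem~\ref{thm:main} over
$\Z/2^N\Z$, where $2^N>Z$ and $N$ is polynomial in the input length and, for
the weighted problems, in $U$. Each ring operation then takes $N^{O(1)}$ time.
When it is convenient to give different vertices different sets of colors, we
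pad the sets to a common size with colors of vertex weight zero. For
$A\subseteq E$, let $c(A)$ be the number of connected components of $(V,A)$.
For $T\subseteq V$, let $c_T(A)$ be the number of these components that
meet~$T$.

\subsection{The Tutte Polynomial and Network Reliability}
\label{sect:tutte}

The Tutte polynomial of $G$ is
\[
  \sum_{A\subseteq E}(x-1)^{c(A)-c(E)}(y-1)^{c(A)+|A|-n}\,.
\]
A loop contributes a factor $y$, so we may assume that there are no loops. It
suffices to know, for all $i$ and $j$, how many sets $A$ have $c(A)=i$ and
$|A|=j$. For a positive integer $q$, the identity of Fortuin and Kasteleyn
\cite{FK72} states that
\[
  \sum_{\sigma\colon V\to[q]}\ \prod_{uv\in E}\bigl(1+w[\sigma_u=\sigma_v]\bigr)
  =\sum_{A\subseteq E}q^{c(A)}w^{|A|}\,.
\]
It is verified by expanding the product. We evaluate the left side by
Theorem~\ref{thm:main} for $q=1,\ldots,n+1$ and $w=0,\ldots,m$, and recover the
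coefficients of the right side by interpolation. This proves
Theorem~\ref{thm:tutte}.

Next suppose that each edge $e$ survives independently with a rational
probability $p_e$, and let $A$ be the set of surviving edges. We want the
probability that a given nonempty set $T$ of terminals lies in one component.
Take $M_e(a,b)=(1-p_e)+p_e[a=b]$, use $q$ colors, and allow only the first
$z\leq q$ colors at the terminals. The partition function is the expected value
of
\[
  z^{c_T(A)}q^{c(A)-c_T(A)}\,.
\]
After clearing denominators, we evaluate it for $1\leq z\leq n+1$ and
$n+1\leq q\leq2n+1$, and interpolate. The desired probability is the
coefficient of $z$ at $q=1$. The time is $2^{O(\varphi(m))}$ times a polynomial
in the input length.

\subsection{The Minimum Steiner Forest Problem}

Here we seek a set $A\subseteq E$ of minimum weight $w(A)$ that connects the two
vertices of each given pair. Regard the pairs as a set $D$ of additional edges.
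Replacing $D$ by a spanning forest of $(V,D)$, we may assume that $|D|<n$. A
set $A$ is feasible if and only if $c(A)=c(A\cup D)$. We therefore evaluate
\begin{equation}
\label{eq:forest}
  \sum_{A\subseteq E}x^{w(A)}y^{c(A)}z^{c(A\cup D)}
\end{equation}
for positive integers $x$, $y$, and $z$.

Take two copies of $G$ and subdivide every edge in both. In the first copy, an
original vertex has a color in $[y]$. The vertex that subdivides $e=uv$ has a
color $(a,\epsilon)\in[y]\times\{0,1\}$ and vertex weight $x^{\epsilon w(e)}$,
where $\epsilon$ indicates whether $e\in A$. Its two edges carry the matrices
\[
  [\sigma_u=a][\epsilon=0]+[\sigma_u=a][\epsilon=1]
  \qquad\text{and}\qquad
  [\epsilon=0]+[\epsilon=1][a=\sigma_v]\,.
\]
The term $[\epsilon=0]$ is free. Each of the other three terms has at most one
nonzero entry in each row and column, and so is binding. The second copy is
built in the same way, with $z$ in place of $y$ and without the vertex weights,
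and it has an additional edge with the identity matrix for each pair in $D$.
Finally, join the two vertices that subdivide $e$ by an edge with the matrix
$[\epsilon=\epsilon']$, which is a sum of two free matrices. This is a $2$-term
model with $O(m)$ edges. For a fixed $A$, the two copies have $y^{c(A)}$ and
$z^{c(A\cup D)}$ colorings of nonzero weight, respectively. Hence the partition
function is (\ref{eq:forest}).

We handle the weights by the embedding used in \cite{BHKK07}. Set $x=2^{m+1}$,
interpolate in $y$ and $z$, and add the coefficients of $y^iz^i$ over all $i$.
The result is the sum of $x^{w(A)}$ over the feasible sets $A$. There are fewer
than $x$ such sets, so the position of the lowest nonzero digit in base $x$ is
the minimum weight. The sum is zero if no set is feasible. This proves
Theorem~\ref{thm:opt}(a).

\subsection{Multicut and Disjoint Paths}

A multicut is a set of edges whose removal separates the two vertices of each
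given pair. Use $n$ colors and put $x=n^n+1$. Give each edge $e$ of $G$ the
matrix $x^{w(e)}+(1-x^{w(e)})[a=b]$, and add an edge with the matrix $1-[a=b]$
for each pair. The partition function is the sum of $x^{w(\sigma)}$ over the
colorings $\sigma$ that separate all the pairs, where $w(\sigma)$ is the weight
of the bichromatic edges of $G$. These edges always form a multicut, and
coloring the components left by an optimal multicut attains the optimum. So the
position of the lowest nonzero digit in base $x$ is the minimum weight, which
gives Theorem~\ref{thm:opt}(b).

For disjoint paths, we may assume that the $k$ pairs are disjoint. Let $T$ be
their union. Use the colors $[y]\times[z]$ with $z\geq k$, and require the
second coordinate to be $i$ at both vertices of the $i$th pair. Give every edge
the matrix $1+[a=b]$. The partition function is
\[
  \sum_{A}y^{c(A)}z^{c(A)-c_T(A)}\,,
\]
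where $A$ ranges over the edge sets in which no component meets two different
pairs. The paths exist if and only if such a set has $c_T(A)=k$. We therefore
interpolate in $y$ and $z$ and test whether some monomial $y^iz^{i-k}$ has a
nonzero coefficient. This gives Theorem~\ref{thm:opt}(c).

\end{document}
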